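\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Equidistribution of the odd part of class numbers of imaginary quadratic fields modulo powers of two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\geq 1$, we prove that the odd part of the class number of $\Q(\sqrt{-d})$ is equidistributed among the odd residue classes modulo $2^k$, as $-d$ runs over the negative fundamental discriminants. Its residue is asymptotically independent of $L(1,\chi_d)$ and of the order of the $2$-part of the principal genus. The proof is unconditional.
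\end{abstract}

\noindent{\small\textbf{Subject Classification Codes:} 11R29, 11R11, 11R45, 11M20}

\section{Introduction}

Let $\cD(X)$ be the set of integers $4<d\leq X$ such that $-d$ is a fundamental discriminant, and let $\chi_d=\leg{-d}{\cdot}$. By Dirichlet's formula, the class number of $\Q(\sqrt{-d})$ is
\[
h(-d)=\frac{\sqrt d}{\pi}L(1,\chi_d)=L(0,\chi_d).
\]
If $\omega(d)$ is the number of primes dividing $d$, genus theory allows us to write
\[
h(-d)=2^{\omega(d)-1+v(d)}\,h^*(d),\qquad v(d)\geq 0,\quad h^*(d)\text{ odd}.
\]

The size of $h(-d)$ is tied to the real zeros $\beta$ of $L(s,\chi_d)$. Ralaivaosaona and Razakarinoro \cite{RR} used this connection to prove that $1-\beta>6.5/\sqrt d$. Recent preprints exclude Siegel zeros altogether \cite{OpenAI,Banks}, and give a proof of the Riemann hypothesis for Dirichlet $L$-functions \cite{Liu}. By Littlewood's bounds, the latter determines $h(-d)$ up to a factor $O(\log\log d)$. None of this says which integers of that size occur as class numbers, and this is the question that we study. We make no use of those preprints.

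The expected answer is given by the heuristics of Cohen and Lenstra \cite{CL}. At the prime $2$ the picture is complete: Fouvry and Kl\"uners \cite{FK} found the distribution of the $4$-rank, and Smith \cite{Smith1,Smith2} that of the whole $2$-part of the principal genus, and so of $v(d)$. Far less is known about $h^*(d)$. The basic result is the average size of the $3$-torsion, due to Davenport and Heilbronn \cite{DH}. There are also many congruences for class numbers modulo small powers of $2$, such as those in \cite{Mordell,Williams}, but we know of no result on how often each residue of $h^*(d)$ occurs. Our main theorem answers this for every power of $2$.

\begin{theorem}\label{thm:main}
Let $k\geq1$ and let $a$ be odd. Then
\[
\lim_{X\to\infty}\frac{\#\{d\in\cD(X):\ h^*(d)\equiv a \pmod{2^k}\}}{\#\cD(X)}=\frac1{2^{k-1}}.
\]
\end{theorem}

This is what the heuristics predict. If $\psi$ is a non-principal character modulo $2^k$, they give $\psi(h^*(d))$ the mean value
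\[
\prod_{p>2}\ \prod_{i\geq1}\frac{1-p^{-i}}{1-\psi(p)p^{-i}}=0 .
\]
No finite part of this product vanishes. So the theorem concerns all odd primes at once, and would not follow from the Cohen--Lenstra law for any finite set of them. It shows, for example, that for at least half of all imaginary quadratic fields the class number is divisible by a prime congruent to $3$ modulo $4$.

The residue of $h^*(d)$ is also independent of the two quantities whose distribution was already known.

\begin{theorem}\label{thm:joint}
Fix an integer $v\geq0$, a residue class $d_1$ modulo $M$, and a real number $t>0$. Let $\mathcal A(X)$ be the set of $d\in\cD(X)$ with $v(d)=v$, $d\equiv d_1\pmod M$ and $L(1,\chi_d)\leq t$. For $k\geq1$ and odd $a$, we have
\[
\#\{d\in\mathcal A(X):\ h^*(d)\equiv a\pmod{2^k}\}=\frac{\#\mathcal A(X)}{2^{k-1}}+o(X).
\]
\end{theorem}

The idea of varying several prime factors of $d$, so that one symbol of top order controls the answer, is Smith's \cite{Smith1}. His method works inside the $2$-class group, which does not determine $h^*(d)$. We reach $h^*(d)$ through the theorem of Dasgupta, Kakde, Silliman and Wang \cite{DKSW} on Stickelberger elements. It lets us write $L(0,\chi_d)$ as a $2$-adic determinant times a unit, and each digit of this unit is a sum of terms involving boundedly many prime factors of $d$. The determinant comes from Fox derivatives of Koch's presentation \cite{Koch}, as in the work of Morishita \cite{Morishita} and Mizusawa \cite{Mizusawa}. We remove the unit, with all other terms of lower order, by the repeated Cauchy--Schwarz argument of Babai, Nisan and Szegedy \cite{BNS}.

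Section~\ref{sec:pre} contains the determinant formula and an estimate for a multilinear character sum. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and Theorem~\ref{thm:joint} in Section~\ref{sec:joint}. Section~\ref{sec:conc} describes what the method leaves open.

\section{Preliminary results}\label{sec:pre}

Throughout, $X$ is large and $S$ is the set of odd primes up to $X$. For a sign $\epsilon$, we define $[\epsilon]\in\F_2$ by $(-1)^{[\epsilon]}=\epsilon$. Quadratic Dirichlet characters are also viewed as Galois characters.

\subsection{A determinant formula for the class number}

Let $\cG$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $S\cup\{2,\infty\}$. Choose a decomposition group at each of these places.
\begin{itemize}
\item At $p\in S$ it is generated by an inertia generator $\tau_p$ and a Frobenius element $\sigma_p$, which we take to fix $\sqrt{p^*}$, where $p^*=\leg{-1}{p}p$. They satisfy the relation $\rho_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-p}=1$.
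\item At $2$ it is generated by inertia elements $\tau_2,\tau_2'$ and a Frobenius element $\sigma_2$, corresponding to $-1$, $5$ and $2$ under local reciprocity. The local pro-$2$ Galois group has one relator $\rho_2$. This lies in the closed normal subgroup generated by $\tau_2$ and $\tau_2'$, because the unramified quotient is free.
\item At $\infty$ it is generated by a complex conjugation $c$.
\end{itemize}
Let $\cF$ be the free pro-$2$ group on $\tau_2,\tau_2'$ and the $\tau_p$. We call these the \emph{generators}, and we fix lifts to $\cF$ of $c$ and of the $\sigma_p$. By Koch's theorem \cite[Chapter 11]{Koch}, the map $\cF\to\cG$ is onto. Its kernel is the closed normal subgroup generated by $c^2$ and the $\rho_p$ with $p\in S\cup\{2\}$, and any one of these relators may be omitted. (The last point reflects the fact that a Brauer class is determined by all but one of its local invariants.)

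Let $G$ be the largest elementary abelian quotient of $\cF$; the generators form a basis of $G$. A continuous cocycle $\kappa$ from $\cF$ to a finitely generated $\Z_2[G]$-module may be prescribed freely on the generators. It factors through $\cG$ exactly when it vanishes on the relators. From $\kappa(gg')=\kappa(g)+g\kappa(g')$ we get, for $p\in S$,
\begin{equation}\label{eq:rel}
\kappa(\rho_p)=(1-\tau_p)\kappa(\sigma_p)+(\sigma_p-\nu_p)\kappa(\tau_p),\qquad \nu_p=1+\tau_p+\dots+\tau_p^{p-1}.
\end{equation}

We need the following case of the work of Dasgupta, Kakde, Silliman and Wang. In the \emph{odd case} put $H=\Q(\sqrt{p^*}:p\in S)$ and $\Sigma=\{\infty\}$. In the \emph{even case} put $H=\Q(\sqrt{-1},\sqrt2,\sqrt p:p\in S)$ and $\Sigma=\{2,\infty\}$. In both cases the pair $(\Sigma,S)$ is $2$-admissible in the sense of \cite{DKSW}. Let
\[
R=\Z_2[\Gal(H/\Q)]/(1+c),
\]
and let $\nabla$ be the Ritter--Weiss module $\nabla_\Sigma^S(H)$ tensored with $R$.

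\begin{lemma}[\cite{DKSW}]\label{lem:dksw}
\begin{enumerate}
\item[(a)] The Fitting ideal of $\nabla$ is generated by the element $\Theta\in R$ such that, for every odd character $\chi$ of $\Gal(H/\Q)$,
\[
\chi(\Theta)=L_\Sigma(0,\chi)\prod_{p\in S}(1-\chi(p)p).
\]
Here $\chi$ is taken to be primitive, and $L_\Sigma$ omits the Euler factor at $2$ in the even case.
\item[(b)] Let $U$ be a finite $R$-module. In the odd case, homomorphisms $\nabla\to U$ correspond naturally to cocycles $\kappa:\cG\to U$ that vanish at $c$ and on inertia at $2$. In the even case they correspond to pairs $(\kappa,y)$, where $\kappa(c)=0$, $y\in U$, and $\kappa(g)=(g-1)y$ on the decomposition group at $2$.
\end{enumerate}
\end{lemma}

Part (a) is \cite[Theorem 1.2]{DKSW}, and part (b) is the cohomological interpretation of $\nabla$ in that paper. One can also read (b) from the definition recalled in \cite[Section 2.1]{DKS}. Cancelling the auxiliary places and $\infty$ there presents $\nabla_\Sigma^S(H)$ as a quotient of $\mathfrak O$, or of $\mathfrak O\oplus\Z[\Gal(H/\Q)]$, by the images of the local modules, where $\mathfrak O$ represents cocycles of the Weil group of $H/\Q$. Over $\Q$, results of the type (a) go back to Burns and Greither \cite{BG} and, at the prime $2$, to Flach \cite{Flach}.

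Now let $d\in\cD(X)$ have an odd prime factor, and let $p_0$ be the least one. Write $-d=\prod_{p\mid d}p^*$, with $2^*\in\{-4,\pm8\}$. For $p\mid d$, let $\kappa_p:\cF\to\Z_2(\chi_d)$ be the cocycle equal to $1$ on the generators at $p$ on which $\chi_d=-1$, and equal to $0$ on all other generators. For $q\mid d$, let $t_q$ be the first generator at $q$ with $\chi_d(t_q)=-1$. Let $\sigma_q'$ be the one of $\sigma_q$ and $t_q\sigma_q$ on which $\chi_d=1$. Define the square matrix
\[
A(d)=\big(\kappa_p(\sigma_q')\big)_{q,p},\qquad p,q\mid d,\quad p,q\neq p_0,
\]
with rows indexed by $q$. Modulo $2$, the cocycle $\kappa_p$ is the quadratic character of discriminant $p^*$. So the reduction $\bar A$ of $A(d)$ is R\'edei's matrix with one row and one column deleted:
\begin{equation}\label{eq:redei}
\bar A_{qp}=\left[\leg{p^*}{q}\right]\quad(p\neq q),\qquad \bar A_{qq}=\left[\leg{-d/q^*}{q}\right].
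\end{equation}
Since $\sigma_q$ fixes $\sqrt{q^*}$, we also have
\begin{equation}\label{eq:entry}
A(d)_{qp}=\begin{cases}\kappa_p(\sigma_q)&\text{if }\bar A_{qq}=0,\\ 1_{p=q}-\kappa_p(\sigma_q)&\text{if }\bar A_{qq}=1.\end{cases}
\end{equation}

\begin{prop}\label{prop:det}
There is an element $u\in\Z_2[G]$, depending only on $X$, $p_0$ and the parity of $d$, such that $\chi_d(u)\in\Z_2^\times$ and
\[
h(-d)=2^{\omega(d)-1}\chi_d(u)\det A(d).
\]
\end{prop}

\begin{proof}
Use the case of Lemma~\ref{lem:dksw} given by the parity of $d$, and omit the relator $\rho_{p_0}$. We describe the objects in part (b) by linear equations.

The unknowns are $z_p=\kappa(\tau_p)$ for $p\in S$, together with $y$ in the even case. The values of $\kappa$ at $\tau_2$ and $\tau_2'$ are $0$ in the odd case, and $(\tau_2-1)y$ and $(\tau_2'-1)y$ in the even case. The equations are
\[
\sigma_p\kappa(\rho_p)=0\quad(p\in S,\ p\neq p_0),\qquad \kappa(c)=0,
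\]
together with $\sigma_2\big(\kappa(\sigma_2)-(\sigma_2-1)y\big)=0$ in the even case. The conditions $\kappa(c^2)=0$ and $\kappa(\rho_2)=0$ follow from these.

There are as many equations as unknowns, so they give a square presentation matrix $\mathbf M$ for $\nabla$. We index the row $\kappa(c)$ by $p_0$ and the column $y$ by $2$. The ring $R$ is local, and $\Theta$ and $\det\mathbf M$ generate the same ideal. Hence $\Theta=u\det\mathbf M$ for a unit $u$, which we lift to $\Z_2[G]$.

Apply $\chi=\chi_d$. On the left we get $h(-d)\prod_{p\in S,\,p\nmid d}(1-\chi(p)p)$. On the right we use \eqref{eq:rel}. If $p\nmid d$, row $p$ becomes $(1-\chi(p)p)z_p$. These rows account for the Euler factors, and leave the block indexed by the primes dividing $d$. If $p\mid d$ is odd and $p\neq p_0$, then $\chi(\nu_p)=1$ and row $p$ becomes
\[
2\chi(\sigma_p)\kappa(\sigma_p)+(1-\chi(\sigma_p))\kappa(\tau_p)=2\kappa(\sigma_p').
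\]
In the even case put $z_2=-2y$. Then $\kappa(t_2)=z_2$, and row $2$ becomes $\kappa(\sigma_2')$. In both cases $\kappa=\sum_{p\mid d}z_p\kappa_p$ on the remaining block. After taking out $\pm2^{\omega(d)-1}$, with a sign depending only on the parity of $d$, we are left with the matrix whose rows are $(\kappa_p(c))_p$ and $(\kappa_p(\sigma_q'))_p$ for $q\neq p_0$.

The cocycles $\sum_{p\mid d}\kappa_p$ and $(1-\chi)/2$ agree on the generators, so they are equal. This cocycle is $1$ at $c$ and $0$ at every $\sigma_q'$. Adding all other columns to column $p_0$ therefore shows that the remaining determinant is $\det A(d)$. We absorb the sign into $u$.
\end{proof}

\subsection{A multilinear character sum}

Every $\xi\in\Z_2[G]$ has a unique expansion $\xi=\sum_J\xi_J\prod_{\tau\in J}(\tau-1)$, where $J$ runs over sets of generators. If $J(d)$ is the set of generators on which $\chi_d=-1$, then
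\begin{equation}\label{eq:expand}
\chi_d(\xi)=\sum_{J\subseteq J(d)}(-2)^{|J|}\xi_J .
\end{equation}
For a generator $\tau$, let $\partial_\tau:\cF\to\Z_2[G]$ be the cocycle equal to $1$ at $\tau$ and $0$ at the other generators. For distinct primes $p',p,q_1,\dots,q_n\in S$, put
\[
E(p',p;q_1,\dots,q_n)=\big(\partial_{\tau_p}\sigma_{p'}\big)_{\{\tau_{q_1},\dots,\tau_{q_n}\}}\bmod 2 .
\]
For the rest of the paper we use the parameters
\[
\ell=\log\log X,\quad z=\exp(\ell^3),\quad Y=\exp\big((\log X)^{1/3}\big),\quad Y'=\exp\big((\log X)^{2/3}\big).
\]

\begin{prop}\label{prop:multi}
Fix $m\geq3$. Let $P_1,\dots,P_m$ be disjoint subsets of $S$, with $P_i$ contained in $(Q_i,2Q_i]$ and in one residue class modulo $8$. Suppose that $z\leq Q_i\leq Y$ for $i<m$ and that $Q_m\geq Y'$. Let $Z\subseteq P_1\times\dots\times P_m$ be defined by prescribing all the symbols $\leg{x_i}{x_{i'}}$ with $i<i'$. Let $w_1,\dots,w_m$ be functions on $P_1\times\dots\times P_m$ with values in $\{0,1\}$, where $w_i$ does not depend on $x_i$. Then
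\[
\sum_{x\in Z}(-1)^{E(x_m,x_{m-1};x_1,\dots,x_{m-2})}\prod_{i=1}^m w_i(x)\ll_m z^{-2^{-m}}Q_1\cdots Q_m .
\]
\end{prop}

\begin{proof}
Put $n=m-2$ and write $x=(q_1,\dots,q_n,p,p')$. Let $F=1_Z\,(-1)^Ew_{m-1}w_m$, extended by zero to all integer points of $\prod(Q_i,2Q_i]$. Let $T$ be the average of $Fw_1\cdots w_n$ over these points. For fixed $p,p'$, apply the Cauchy--Schwarz inequality once for each $q_i$, removing $w_i$ and duplicating $q_i$. With H\"older's inequality in $(p,p')$, this gives
\[
|T|^{2^n}\leq \mathop{\mathbb E}_{q^0,\,q^1}\ \mathop{\mathbb E}_{p,\,p'}\ \prod_{\epsilon\in\{0,1\}^n}F(q_1^{\epsilon_1},\dots,q_n^{\epsilon_n},p,p').
\]
The terms with $q_i^0=q_i^1$ for some $i$ contribute $O(1/z)$. So it is enough to fix distinct $q_i^0,q_i^1\in P_i$ for $i\leq n$, and to show that the inner average is $O(z^{-1/4})$.

Let $L=\Q\big(\sqrt{q_i^0q_i^1}:i\leq n\big)$. This field is real, unramified at $2$, and of degree $N=2^n$. If the product over $\epsilon$ is not zero, then $p$ and $p'$ split completely in $L$. Write the condition on $\leg p{p'}$ as $\frac12\big(1\pm\leg p{p'}\big)$. We must then bound the sums
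\[
B=\sum_{p,p'}\alpha(p)\beta(p')\leg{p}{p'}^{\iota}(-1)^{\Phi(p,p')},\qquad \Phi(p,p')=\sum_\epsilon E(p',p;q_1^{\epsilon_1},\dots,q_n^{\epsilon_n}),
\]
where $\iota\in\{0,1\}$, and $\alpha,\beta$ are bounded by $1$ and supported on primes of $P_{m-1}$ and $P_m$ that split completely in $L$.

The map $G\to\Gal(L/\Q)$ sends $\tau_{q_i^0}$ and $\tau_{q_i^1}$ to one element $\gamma_i$, and all other generators to $1$. Let $U=\F_2[\Gal(L/\Q)]$, and let $\delta_p:\cF\to U$ be the image of $\partial_{\tau_p}$. Let $\lambda:U\to\F_2$ be the coefficient of $\gamma_1\cdots\gamma_n$. This is also the coefficient of $\prod_i(\gamma_i-1)$ in the basis of products of the $\gamma_i-1$. Since $(\gamma_i-1)^2=0$ in $U$, we obtain
\[
\Phi(p,p')=\lambda\big(\delta_p(\sigma_{p'})\big).
\]

Sort the primes $p$ by the $2n$ values of $\delta_p$ at the relators $\rho_{q_i^0}$ and $\rho_{q_i^1}$. There are $O_m(1)$ classes, so we may assume that $\alpha$ is supported on one of them. Let $p_1\neq p_2$ be in the support of $\alpha$, and put $\delta=\delta_{p_1}+\delta_{p_2}$. Then $\delta$ vanishes on the $2n$ relators just mentioned, and it vanishes on all the others as well:
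\begin{itemize}
\item For any other $q\in S$, the element $\tau_q$ acts trivially on $U$, so \eqref{eq:rel} gives $\delta(\rho_q)=(\sigma_q-1)\delta(\tau_q)$. Here $\delta(\tau_q)=0$ unless $q\in\{p_1,p_2\}$, and in that case $\sigma_q$ acts trivially.
\item The elements $\tau_2,\tau_2'$ act trivially and $\delta$ vanishes on them. Hence $\delta(\rho_2)=0$.
\item The element $c$ acts trivially, so $\delta(c^2)=2\delta(c)=0$.
\end{itemize}
Thus $\delta$ is a cocycle of $\cG$. The restriction of $(-1)^{\lambda\circ\delta}$ to the subgroup fixing $L$ is a character of order at most $2$. Multiply it by the $\iota$-th power of the character of $\Q(\sqrt{p_1p_2})$, and call the result $\eta_{p_1,p_2}$. This is a ray class character of $L$ modulo $p_1p_2\prod_iq_i^0q_i^1$ and the real places.

The character $\eta_{p_1,p_2}$ is not trivial. Indeed, $\delta(g\tau_{p_1}g^{-1})$ is the image of $g$ in $\Gal(L/\Q)$. So $(-1)^{\lambda\circ\delta}$ is ramified at exactly one of the $N\geq2$ primes above $p_1$, while the character of $\Q(\sqrt{p_1p_2})$ is ramified at all of them.

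Fix $p_*$ in the support of $\alpha$, and put $\eta_p=\eta_{p,p_*}$ for $p\neq p_*$ and $\eta_{p_*}=1$. Let $\mathfrak p'$ be the prime of $L$ above $p'$ determined by $\sigma_{p'}$. The sum over $p$ in $B$ has the same absolute value as $\sum_p\alpha(p)\eta_p(\mathfrak p')$. By the Cauchy--Schwarz inequality and positivity,
\[
|B|^2\ll Q_m\sum_{\mathrm N\mathfrak a\leq 2Q_m}\Big|\sum_p\alpha(p)\eta_p(\mathfrak a)\Big|^2,
\]
where $\mathfrak a$ runs over the integral ideals of $L$. For $p_1\neq p_2$, the product $\eta_{p_1}\eta_{p_2}$ is the non-trivial character $\eta_{p_1,p_2}$, possibly taken to a larger modulus $\mathfrak m$. Landau's extension of the P\'olya--Vinogradov inequality \cite{Landau} bounds its sum over $\mathrm N\mathfrak a\leq 2Q_m$ by
\[
O_N\big((\operatorname{disc}(L)\,\mathrm N\mathfrak m)^2\,Q_m^{1-2/(N+1)}\big),
\]
and $\operatorname{disc}(L)\,\mathrm N\mathfrak m\leq Y^{O_m(1)}$. There are $O_N(Q_m(\log X)^N)$ ideals in the sum. Therefore
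\[
|B|^2\ll (Q_{m-1}Q_m)^2\left(\frac{(\log X)^N}{Q_{m-1}}+Y^{O_m(1)}Q_m^{-2/(N+1)}\right)\ll (Q_{m-1}Q_m)^2z^{-1/2},
\]
which is the required bound.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Both theorems will follow from the next estimate.

\begin{prop}\label{prop:sum}
Fix a non-principal character $\psi$ modulo a power of $2$, an integer $v\geq0$, and a residue class $d_1$ modulo $M$. Then
\[
\sum_{\substack{d\in\cD(X),\ v(d)=v\\ d\equiv d_1\ (\mathrm{mod}\ M)}}\psi(h^*(d))=o(X).
\]
\end{prop}

We may assume that $8\mid M$. Let $2^{j+1}$ be the conductor of $\psi$. Then $j\geq1$, and
\begin{equation}\label{eq:psi}
\psi(1+2^jy)=(-1)^y\qquad(y\in\Z_2).
\end{equation}
Put $m_0=j+v+2$ and $\theta=\frac12\,4^{-m_0}$. Implied constants may now depend on $j$, $v$ and $M$.

\subsection{Dividing the discriminants into cells}

Cut $(z,\infty)$ into the intervals $(ze^{i/\log X},ze^{(i+1)/\log X}]$ with $i\geq0$. For $d\in\cD(X)$ write $d=d_0q_1\cdots q_r$, where all primes dividing $d_0$ are at most $z$, and $z<q_1<\dots<q_r$ are primes. Let $I_s$ be the interval containing $q_s$, and let $Q_s$ be its left endpoint. Put $W=\{1,\dots,r\}$. Let $W_1$ be the set of $s\in W$ with $Q_s\leq Y$, and $W_2$ the set of those with $Q_s\geq Y'$.

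\begin{lemma}\label{lem:typical}
All but $o(X)$ of the $d\in\cD(X)$ have the following properties.
\begin{enumerate}
\item[(i)] We have $2\leq\omega(d_0)\leq\ell^{1/2}$, $r\leq2\ell$ and $|W_1|,|W_2|\geq\ell/4$. At least $\ell/3$ of the $q_s$ are congruent to $3$ modulo $4$.
\item[(ii)] The intervals $I_s$ are distinct, and $d_0\prod_s\max I_s\leq X$.
\item[(iii)] For each fundamental discriminant $D\neq1$ dividing $8d_0$, more than $m_0$ of the $q_s$ satisfy $\leg D{q_s}=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the Tur\'an--Kubilius inequality. The number of $d\leq X$ with two prime factors in one interval is $O(X\ell/\log X)$. If $r\leq2\ell$ and the inequality in (ii) fails, then $d>Xe^{-2\ell/\log X}$. This proves (ii).

The mean of $\log d_0$ is $O(\log z)$, so for (iii) we may assume that $|D|\leq8\exp(\ell^4)$. Let $\mathcal E$ be the set of primes $q\in(Y',X^{1/2}]$ with $\leg Dq=-1$. The prime number theorem for characters \cite[Chapter 20]{Davenport} gives $\sum_{q\in\mathcal E}1/q\geq\ell/6-O(1)$. (The term from an exceptional zero could only increase this sum.) Let $\omega_{\mathcal E}(d)$ count the prime factors of $d$ in $\mathcal E$. The standard upper bound for sums of non-negative multiplicative functions \cite[Chapter 0]{HT} gives
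\[
\sum_{d\leq X,\ D\mid 8d}2^{-\omega_{\mathcal E}(d)}\ll\frac X{|D|}e^{-\ell/12}.
\]
Summing over $D$, we find that (iii) fails for $O(X\ell^4e^{-\ell/12})=o(X)$ of the remaining $d$.
\end{proof}

Partition the integers $d$ with these properties into \emph{cells}, by fixing $d_0$, $r$, the intervals $I_s$, the residues $q_s\bmod M$, and the symbols $\leg p{q_s}$ for odd $p\mid d_0$. The properties in the lemma depend only on these data. So in a cell the primes $q_s$ range independently over fixed subsets of the $I_s$. The prime $p_0$, the parity of $d$, the value of $2^*$ and the residue $d\bmod M$ are constant on a cell. We index the rows and columns of $A(d)$ by $W$ and the primes $p\mid d_0$ other than $p_0$.

The \emph{volume} of a cell is $\vol=Q_1\cdots Q_r\leq X/d_0$. For each $d_0$ there are $\exp(O(\ell^2))$ cells, and $\sum 1/d_0\ll\log z$. Hence the total volume is at most $X\exp(O(\ell^2))$. As $z=\exp(\ell^3)$, for every fixed $\epsilon>0$ we have
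\begin{equation}\label{eq:volume}
\sum_{\text{cells}}\exp(O(\ell^2))\,z^{-\epsilon}\vol=o(X).
\end{equation}

\subsection{The R\'edei matrix}

Call $\bar A$ \emph{generic} if the following holds. Whenever $(x,y)\neq(0,0)$, and each of $\bar Ax$ and $\bar A^{\mathsf T}y$ has at most $m_0$ non-zero coordinates, we have
\begin{equation}\label{eq:balanced}
\Big|\sum_{s\in W_i}(-1)^{x_s+y_s}\Big|\leq\theta|W_i|\qquad(i=1,2).
\end{equation}

\begin{lemma}\label{lem:generic}
The matrix $\bar A$ is generic for all but $o(X)$ of the $d$ in the cells.
\end{lemma}

\begin{proof}
Fix a cell. On it, $\bar A$ is determined by the symbols $\leg{q_s}{q_t}$ with $s<t$. We use the bound
\[
\sum_{\substack{a\leq A,\ b\leq B\\ a,\,b\text{ odd}}}\alpha_a\beta_b\leg ab\ll AB\min(A,B)^{-1/32}\qquad(|\alpha_a|,|\beta_b|\leq1),
\]
for which see \cite[Lemma 4]{HB}. It shows that any non-empty product of these symbols has sum $O(z^{-1/32}\vol)$ over the cell. So each choice of the symbols is taken by a fraction $2^{-\binom r2}$ of the cell, with an error $O(z^{-1/32}\vol)$. By \eqref{eq:volume}, it is enough to show that independent uniform symbols give a generic matrix with probability $1-o(1)$, uniformly in the cell.

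Changing the symbol of the pair $s,t$ changes the four entries whose indices are in $\{s,t\}$. Hence $\bar A=\bar A_*+\Lambda$, where $\bar A_*$ is fixed, and $\Lambda$ is uniform among the symmetric matrices supported on $W\times W$ with $\Lambda\one=0$. Here $\one$ is the all-ones vector on $W$. By quadratic reciprocity and Lemma~\ref{lem:typical}(i), the $W\times W$ block $\Omega$ of $\bar A+\bar A^{\mathsf T}$ is fixed and has rank at least $\ell/3-1$. We write $x_W$ for the restriction of $x$ to $W$, and we identify vectors with sets of primes.

First suppose that $x\neq0$ and $x_W\in\{0,\one\}$. By \eqref{eq:redei}, we have $(\bar Ax)_s=\big[\leg D{q_s}\big]$ for $s\in W$, where
\[
D=\prod_{p\in x}p^*\ \text{ if }x_W=0,\qquad D=\prod_{p\mid d,\ p\notin x}p^*\ \text{ if }x_W=\one .
\]
In both cases $D\neq1$, since $p_0\notin x$, and $D\mid d_0$. So $\bar Ax$ has more than $m_0$ non-zero coordinates, by Lemma~\ref{lem:typical}(iii).

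The same holds for $\bar A^{\mathsf T}y$ if $y\neq0$ and $y_W\in\{0,\one\}$. Indeed, $\bar A_{qs}=\big[\leg q{q_s}\big]$ for $q\neq q_s$, and $\bar A_{ss}=\big[\leg{d/q_s}{q_s}\big]$. Hence $(\bar A^{\mathsf T}y)_s=\big[\leg b{q_s}\big]$, where $b=\prod_{q\in y}q$ if $y_W=0$, and $b=d/\prod_{q\in y}q$ if $y_W=\one$. In both cases $b$ divides $d_0$ and is not a square.

We may therefore assume that each of $x,y$ is either zero or has restriction to $W$ outside $\{0,\one\}$. Fix the coordinates of $x,y$ outside $W$, and fix the sparse vectors $(\bar Ax)_W$ and $(\bar A^{\mathsf T}y)_W$. There are $\exp(O(\ell^{1/2}))$ choices for these. By Hoeffding's inequality, $O(2^re^{-\theta^2\ell/8})$ values of $x_W+y_W$ violate \eqref{eq:balanced}. We bound the expected number of violating pairs in three cases.
\begin{itemize}
\item One of $x,y$ is zero, say $y$. Then $\Lambda x_W$ is uniform on a space of dimension $r-1$. The expected number is $O(e^{-\theta^2\ell/8})$.
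\item The vectors $x_W,y_W,\one$ are independent. Then $(\Lambda x_W,\Lambda y_W)$ is uniform on a space of dimension $2r-3$. The expected number is again $O(e^{-\theta^2\ell/8})$.
\item Both $x$ and $y$ are non-zero, and $x_W+y_W\in\{0,\one\}$. Adding the two prescribed vectors cancels $\Lambda$ and determines $\Omega x_W$. This leaves $O(2^{r-\ell/3})$ possibilities for $x_W$, each of probability at most $2^{1-r}$. The expected number is $O(2^{-\ell/3})$.
\end{itemize}
Each of these bounds is still $o(1)$ after multiplication by $\exp(O(\ell^{1/2}))$.
\end{proof}

Let $B$ be a square matrix over $\Z_2$ with $\det B\neq0$. Its \emph{type} is the triple $(v_2(\det B),e,C)$, where $e\geq 0$ is least such that $2^eB^{-1}$ is integral, and $C$ is the reduction of $2^eB^{-1}$ modulo $2$. Note that $C\neq0$. By Proposition~\ref{prop:det}, $v_2(\det A(d))=v(d)$. So if $v(d)=v$, then $e\leq v$ and $\dim\ker\bar A\leq v$.

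\begin{lemma}\label{lem:pattern}
Suppose that $\bar A$ is generic and $A(d)$ has type $(v,e,C)$. Put $m=j+e+2$. Then there are distinct indices $s_1,\dots,s_{m-1}\in W_1$ and $s_m\in W_2$ such that $C_{s_{m-1}s_m}=1$, and $C_{s_is_{i'}}=0$ for every other ordered pair with $i\neq i'$.
\end{lemma}

\begin{proof}
Suppose that we have at most $2m_0$ functions $W_i\to\F_2$, all of whose non-trivial linear combinations satisfy the bound in \eqref{eq:balanced}. By Fourier inversion, they take any prescribed values simultaneously at no fewer than $(4^{-m_0}-\theta)|W_i|>m_0$ indices. We use this in two ways.

\medskip\noindent\textbf{Case $e=0$.} Here $C=\bar A^{-1}$. Choose $s_m\in W_2$ freely, and then choose $s_{m-1},\dots,s_1\in W_1$ in turn. At each step we must prescribe the functions $t\mapsto C_{ts}$ and $t\mapsto C_{st}$, for the indices $s$ already chosen. A non-trivial combination of them has the form $x+y$, where $\bar Ax$ and $\bar A^{\mathsf T}y$ are supported on the chosen indices and are not both zero. So \eqref{eq:balanced} applies, and the next index exists.

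\medskip\noindent\textbf{Case $e\geq1$.} Here $\bar AC=C\bar A=0$. Take bases $(x^{(a)})$ of $\ker\bar A$ and $(y^{(b)})$ of $\ker\bar A^{\mathsf T}$. Then
\[
C_{st}=\sum_{a,b}c_{ab}\,x^{(a)}_sy^{(b)}_t,
\]
and $c_{ab}=1$ for some pair $(a,b)$. Genericity applies to all non-trivial combinations of these basis vectors, of which there are at most $2v$. Choose $s_{m-1}\in W_1$ where only $x^{(a)}$ is non-zero, and $s_m\in W_2$ where only $y^{(b)}$ is non-zero. Choose $s_1,\dots,s_{m-2}\in W_1$ where all the basis vectors vanish.
\end{proof}

\subsection{Final steps}

Fix a cell contained in the class $d_1\bmod M$, a generic matrix $\bar A$, and a type $(v,e,C)$, all three of which occur together for some $d$. There are $\exp(O(\ell^2))$ choices of $\bar A$ and of the type in each cell. By \eqref{eq:volume} and Lemmas~\ref{lem:typical} and~\ref{lem:generic}, Proposition~\ref{prop:sum} will follow if we show that
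\begin{equation}\label{eq:goal}
\sum\psi(h^*(d))\ll\exp(O(\ell^2))\,z^{-2^{-m_0}}\vol,
\end{equation}
where the sum is over the $d$ in the cell with this matrix $\bar A$ and this type.

Take $m=j+e+2$ and $s_1,\dots,s_m$ from Lemma~\ref{lem:pattern}. Fix all the other primes $q_s$, and write $x_i=q_{s_i}$. The tuples $x=(x_1,\dots,x_m)$ that give the matrix $\bar A$ form a set $Z$ as in Proposition~\ref{prop:multi}, unless there are none. The symbols involving a fixed prime are absorbed into the sets $P_i$.

We now examine how $A=A(d)$ depends on $x\in Z$. By \eqref{eq:entry}, the entry in row $q$ and column $p$ is $\chi_d(\partial_{\tau_p}\sigma_q)$, up to a sign and an additive constant that do not depend on $x$. (For $p=2$, replace $\partial_{\tau_p}$ by a fixed sum of $\partial_{\tau_2}$ and $\partial_{\tau_2'}$.) Expand it by \eqref{eq:expand}. The term of a set $J$ depends on $x_i$ only if $\tau_{x_i}\in J$, or $x_i$ is the prime of the row or the column. So a term that involves all $m$ variables has $|J|\geq m-2$. Equality requires that the row and column belong to two different variables, and that $J$ consists of the generators of the other $m-2$.

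Consequently, on $Z$,
\begin{equation}\label{eq:split}
A\equiv A_1(x)+\dots+A_m(x)+2^{m-2}\mathbf E(x)\pmod{2^{m-1}}.
\end{equation}
Here $A_i$ is defined on all of $P_1\times\dots\times P_m$, has entries in $\{0,\dots,2^{m-1}-1\}$, and does not depend on $x_i$. The matrix $\mathbf E$ is supported on the positions $(s_i,s_{i'})$ with $i\neq i'$. Its entry there is $E(x_i,x_{i'};\cdot)$, with the other $m-2$ variables in the last place. In the same way, \eqref{eq:expand} gives
\[
\chi_d(u)\equiv u_1(x)+\dots+u_m(x)\pmod{2^{m-1}},
\]
where $u_i\in\{0,\dots,2^{m-1}-1\}$ does not depend on $x_i$.

Split $Z$ according to the values of $A_1,\dots,A_m,u_1,\dots,u_m$. There are $\exp(O(\ell^2))$ pieces. Each is cut out of $Z$ by a product $w_1\cdots w_m$ as in Proposition~\ref{prop:multi}. On a piece, $A^\flat=\sum A_i$ and $u^\flat=\sum u_i$ are constant.

By \eqref{eq:split}, we have $A=A^\flat+2^{j+e}\mathbf E'$ with $\mathbf E'\equiv\mathbf E\pmod2$. If $A$ has type $(v,e,C)$, then
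\[
A^\flat=A\big(1-2^j(2^eA^{-1})\mathbf E'\big),
\]
and the last factor is congruent to the identity modulo $2$. So $A^\flat$ has the same type. The converse holds by the same argument. Thus either every point of a piece has type $(v,e,C)$, or none has. In the first case,
\[
\frac{\det A^\flat}{\det A}\equiv1+2^j\tr(C\mathbf E)\pmod{2^{j+1}},
\]
and Lemma~\ref{lem:pattern} gives $\tr(C\mathbf E)=E(x_m,x_{m-1};x_1,\dots,x_{m-2})$ in $\F_2$.

Proposition~\ref{prop:det} says that $h^*(d)=\chi_d(u)\,2^{-v}\det A$. Since $m-1\geq j+1$, we deduce from \eqref{eq:psi} that
\[
\psi(h^*(d))=\psi\big(u^\flat\,2^{-v}\det A^\flat\big)\,(-1)^{E(x_m,x_{m-1};x_1,\dots,x_{m-2})}.
\]
The first factor is constant on the piece. By Proposition~\ref{prop:multi}, the sum over the piece is $O(z^{-2^{-m}}Q_{s_1}\cdots Q_{s_m})$. Summing over the pieces and the fixed primes gives \eqref{eq:goal}, because $m\leq m_0$. This proves Proposition~\ref{prop:sum}.

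To deduce Theorem~\ref{thm:main}, we use the consequence
\[
\lim_{v_0\to\infty}\ \limsup_{X\to\infty}\ \frac1X\#\{d\in\cD(X):v(d)>v_0\}=0
\]
of Smith's theorem \cite{Smith1,Smith2}. Apply Proposition~\ref{prop:sum} with $M=1$ to each $v\leq v_0$, and let $v_0\to\infty$. We get $\sum_{d\in\cD(X)}\psi(h^*(d))=o(X)$ for every non-principal $\psi$ modulo $2^k$. As $\#\cD(X)\sim3X/\pi^2$, the theorem follows from the orthogonality of characters.\qed

\section{Proof of Theorem \ref{thm:joint}}\label{sec:joint}

We use two classical facts about $L(1,\chi_d)$, which go back to Chowla and Erd\H os \cite{CE}; see also \cite{GS}. First, $L(1,\chi_d)$ has a continuous limiting distribution over $d\in\cD(X)$. Second, for every $\epsilon>0$ there is an $N$ such that
\[
\Big|L(1,\chi_d)-\sum_{n\leq N}\frac{\chi_d(n)}n\Big|\leq\epsilon
\]
for all but $\epsilon X$ of the $d\in\cD(X)$, once $X$ is large.

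The truncated sum is a periodic function of $d$. So the condition that it be at most $t$, together with $d\equiv d_1\pmod M$, defines a finite union of residue classes. Let $\mathcal A'(X)$ be the set of $d\in\cD(X)$ in these classes with $v(d)=v$. By Proposition~\ref{prop:sum},
\[
\sum_{d\in\mathcal A'(X)}\psi(h^*(d))=o(X)
\]
for every non-principal $\psi$ modulo $2^k$.

The sets $\mathcal A(X)$ and $\mathcal A'(X)$ differ only in the $\epsilon X$ exceptions and in those $d$ with $|L(1,\chi_d)-t|\leq\epsilon$. By continuity, the density of the latter tends to $0$ with $\epsilon$. Hence $\sum_{d\in\mathcal A(X)}\psi(h^*(d))=o(X)$, and orthogonality completes the proof.\qed

\section{Concluding remarks}\label{sec:conc}

The proof uses only a bounded number of the prime factors of $d$ at a time, namely $j+e+2$ of them for a character of conductor $2^{j+1}$. It does need at least three. For a prime $d=p\equiv3\pmod 4$, the matrix $A(d)$ is empty and Proposition~\ref{prop:det} gives no information. So we do not settle Dirichlet's question about the sign in
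\[
\Big(\frac{p-1}2\Big)!\equiv(-1)^{(h(-p)+1)/2}\pmod p\qquad(p>3),
\]
for which see \cite{Mordell}. Theorem~\ref{thm:main} with $k=2$ answers the corresponding question for all discriminants taken together.

The method also gives nothing modulo an odd prime. It rests on the congruence of all quadratic characters modulo $2$, which is what makes the expansion \eqref{eq:expand} useful. In particular, we cannot name a prime $p\equiv3\pmod4$ that divides a positive proportion of the class numbers. Finally, we have not tried to obtain a rate of convergence. The two character sum estimates save more than any power of $\log X$. A rate would require keeping track of the dependence on $v$, and a quantitative bound for the number of $d$ with $v(d)$ large.

\end{document}
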